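\documentclass{amsart}
\usepackage{amssymb}

\title[Relations among commutators]{Relations among commutators in nuclear $\mathcal{Z}$-stable C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}{Definition}[section]
\newtheorem*{qu}{Question}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Mul}{\mathcal{M}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
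\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $\A$ be a nuclear $\Z$-stable C*-algebra, and let
$T:\A\to E_u=\A/\overline{[\A,\A]}$ be its universal trace.

We prove that the purely algebraic Hochschild homology of $\A$ over $\Q$ vanishes in every positive degree. Thus $T$ determines the whole additive K-theory of $\A$: its cyclic homology is $E_u$ in even degrees and zero in odd degrees. Neither simplicity nor a unit is assumed.

We also compute the Hochschild and cyclic homology over $\C$, and the relative algebraic K-theory of truncated polynomial algebras over $\A$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\A$ be a C*-algebra, and write $[a,b]=ab-ba$.

\begin{qu}
\makebox{ }
\begin{enumerate}
\item Is every element killed by the bounded traces a finite sum of commutators?
\item Does every relation $\sum_j[a_j,b_j]=0$ follow from biadditivity and the identity $[ab,c]-[a,bc]+[ca,b]=0$? What about the relations among these relations, and so on?
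\end{enumerate}
\end{qu}

Both questions concern the Hochschild homology $HH_*(\A)$ of the ring $\A$, with uncompleted tensor products over $\Q$. The first asks whether $HH_0(\A)=\A/[\A,\A]$ equals $E_u=\A/\overline{[\A,\A]}$. The second asks whether $HH_n(\A)=0$ for $n\geq1$.

The first question is well understood for regular C*-algebras. Fack \cite{Fack} answered it for simple AF-algebras, and de la Harpe and Skandalis \cite{HS} used his method to identify the kernel of their determinant with the commutator subgroup. These results were extended by Thomsen \cite{Thomsen} and, for the determinant on TAI-algebras and on many algebras of real rank zero, by Ng \cite{Ng}. Ng and Robert \cite{NgRobert} answered the first question positively for pure C*-algebras whose quasitraces are traces. This includes all nuclear algebras that absorb the Jiang--Su algebra $\Z$. Without regularity the answer is negative, even for simple AH-algebras \cite{Robert}.

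Much less is known about the second question. Wodzicki \cite{WodzickiStable} proved that the cyclic homology of a stable C*-algebra vanishes, and Corti\~nas and Phillips \cite{CP} extended results of this type to properly infinite tensor factors. Such algebras have no bounded traces. For a nuclear C*-algebra the \emph{continuous} Hochschild homology vanishes in positive degrees, by amenability \cite{Haagerup}. This does not decide the algebraic question: already $HH_n(\C)=\Omega^n_{\C/\Q}$ is nonzero for every $n$.

Our main result (Theorem \ref{thm:main}) is that for every nuclear $\Z$-stable C*-algebra $\A$,
\[
HH_n(\A)=0\qquad\text{for all }n\geq1 .
\]
There is no hypothesis on the ideals or on the trace simplex, and the UCT is not used. The result covers all the algebras of the classification program. To our knowledge it is new even for the CAR algebra.

Cyclic homology is the additive analogue of algebraic K-theory, and the de la Harpe--Skandalis determinant is the degree one case of the comparison between the two (see \cite{DT}). Our theorem gives $HC_{2j}(\A)=E_u$ and $HC_{2j+1}(\A)=0$. On the multiplicative side, it shows that $K_n(\A[t]/t^{m+1},(t))$ is $E_u^m$ in every odd degree and zero in every even degree (Corollary \ref{cor:K}). Over $\C$ the answer is different: $HH_{2j}(\A/\C)=E_u\otimes_\C\operatorname{Sym}^j\Omega^1_{\C/\Q}$ (Corollary \ref{cor:C}). We do not compute the higher algebraic K-theory of $\A$ itself, and we do not know whether nuclearity can be dropped.

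As in \cite{Fack}, \cite{HS} and \cite{Ng}, we replace a given element by equivalent ones of smaller and smaller norm and support, and then add these up. In positive degrees each step meets a new difficulty. First, the averages supplied by amenability involve unboundedly many tensors. We instead lift a cycle to the unitary group and average over tensor powers (Sections \ref{sec:unitary}--\ref{sec:norm}). Second, the entries of a cycle need not commute with any nonscalar element, so approximate centrality does not divide it into equal pieces. We instead solve an overdetermined system of commutator equations exactly, modulo small supports (Section \ref{sec:support}). Third, the number of tensors grows at each step. This is dealt with in Section \ref{sec:main}.

Several ideas are borrowed. Lemma \ref{lem:metric} uses Scorichenko's additivity argument, and Proposition \ref{prop:unitary} follows the method of Djament and Vespa (see \cite{DV}, \cite{Djament}). The direct sum of tensor powers in Theorem \ref{thm:hyperfinite} is the catalyst of \cite{DFLY}. The passage from single traces to all traces is a simple form of the arguments of \cite{Ozawa} and \cite{CETWW}. Formula (\ref{eq:sigma}) is a free version of the usual formula for integrating a locally nilpotent derivation.

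We now fix notation. Algebras are over $\Q$ and need not be unital, and $B^+$ is the unitization of $B$. Tensor products in chain complexes are algebraic and over $\Q$. Tensor products of operator algebras are spatial. For a $B$-bimodule $V$, let $C_p(B;V)=V\otimes B^{\otimes p}$, with Hochschild boundary $b$ and homology $H_p(B;V)$, and let $C(B)=C(B;B)$. We put $HH_n(B)=\ker(H_n(B^+;B^+)\to H_n(\Q;\Q))$. This functor commutes with filtered colimits. Our basic reference is \cite{Loday}.

We write $\R$ for the hyperfinite II$_1$ factor, $\K$ for the compact operators, and $\A_\infty=\ell^\infty(\A)/c_0(\A)$. For a trace $\tau$ and $a\geq0$, $d_\tau(a)=\lim_k\tau(a^{1/k})$. For C*-algebras, $\bigoplus$ is the $c_0$-sum, while $\prod$ is the algebraic product, with no boundedness condition.

\section{Some homological lemmas}

We use the following standard facts about H-unital algebras.
\begin{enumerate}
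\item[(H1)] Suppose that for any $a_1,\dots,a_k\in I$ there are $b_j,c\in I$ such that $a_j=b_jc^2$, and such that $c$ and $c^2$ have the same one-sided annihilators. Then $I$ is H-unital (triple factorization, \cite{SW}). Taking $c=(\sum a_j^*a_j)^{1/8}$, this applies to C*-algebras, to their algebraic products, and to the algebras $\J$ and $\N_e$ of Sections \ref{sec:support} and \ref{sec:main}.
\item[(H2)] If $I$ is H-unital, then $HH_*(I)=H_*(I;I)$, and the corner embeddings $I\to\M_d(I)$ all induce the same isomorphism. If moreover $I$ is an ideal of $B$, then $C(I)\to\ker(C(B)\to C(B/I))$ is a quasi-isomorphism, and $HH_*$ has a long exact sequence for $I\to B\to B/I$ (excision, \cite{Wodzicki}).
\item[(H3)] Let $I$ be an ideal of $B$ and $V$ a $B$-bimodule. Then $H_*(I;V)=H_*(B;V)$ if $V=I$ is H-unital, or if $I$ contains a local unit for each finite subset of $I\cup V$ (\cite{Wodzicki}, \cite{GG}).
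\end{enumerate}

For $y\in B$, let $\iota_y(v\otimes a_1\otimes\dots\otimes a_p)=\sum_{j=0}^p(-1)^jv\otimes\dots\otimes a_j\otimes y\otimes a_{j+1}\otimes\dots\otimes a_p$, and let $\ad y$ act on tensors as a derivation. Then (\cite{Loday}, 1.3.3)
\begin{equation}\label{eq:cartan}
b\iota_y+\iota_yb=-\ad y .
\end{equation}

Let $\mathcal L^2\subset B(\ell^2)$ be the Hilbert--Schmidt ideal, and let $e$ be the projection onto the first vector of the basis $\delta_1,\delta_2,\dots$.

\begin{lem}\label{lem:swindle}
Let $B$ and $B(\ell^2)$ be commuting unital subalgebras of a unital algebra $E$. Let $W$ be a $B$-bimodule, $V$ an $E$-bimodule, and $\phi:W\otimes\mathcal L^2\to V$ a bimodule map for both subalgebras. Then the map $H_*(B;W)\to H_*(E;V)$ induced by $a\mapsto ae$, $w\mapsto\phi(w\otimes e)$ is zero.
\end{lem}

\begin{proof}
Let $s_0\delta_j=\delta_{2j}$, $s_1\delta_j=\delta_{2j+1}$ and $c\delta_j=c_j\delta_j$, where
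\begin{equation}\label{eq:tree}
c_j=2^{-\lfloor\log_2j\rfloor-1}.
\end{equation}
Then $c\in\mathcal L^2$ and $e=\sum_{i=0,1}(c-s_ics_i^*)=\sum_{i=0,1}[cs_i^*,s_i]$.

Let $x$ be a cycle in $C(B;W)$. Let $x(z)\in C(E;V)$ be obtained by applying $\phi(\cdot\otimes z)$ to the coefficient and keeping the other entries. By (\ref{eq:cartan}), $x(e)=-\sum_i(\ad s_i)\,x(cs_i^*)$ is a boundary. Both $x(e)$ and the image of $x$ lie in $C(Be+B(1-e);eVe)$, and they have the same projection to $C(Be;eVe)$. This projection is a quasi-isomorphism by (H3).
\end{proof}

\begin{lem}\label{lem:product}
Let $B_0,B_1,\dots$ be unital algebras. Then the map
\[
\varinjlim_{(d_k)}HH_n\Big(\prod_k\M_{d_k}(B_k)\Big)\longrightarrow\prod_kHH_n(B_k)
\]
is bijective. Here the limit is over sequences of positive integers, along corner embeddings.
\end{lem}

\begin{proof}
The corresponding statement for $K_{n+1}$ holds, because K-theory commutes with products of additive categories (\cite{Carlsson}, \cite{KW}). Apply it to the $B_k$ and to the dual numbers $B_k[\epsilon]$. By Goodwillie's theorem \cite{Goodwillie} and the K\"unneth formula \cite{Kassel}, there are natural isomorphisms
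\[
K_{n+1}(B[\epsilon],(\epsilon))\cong HC_n(B[\epsilon],(\epsilon))\cong\bigoplus_{i\geq0}HH_{n-2i}(B).
\]
So our map is a direct summand of a bijection.
\end{proof}

\begin{lem}\label{lem:derivations}
Let $n\geq0$ and $r=n+1$, and let all indices below run from $1$ to $r$. Let $\psi:S\to E$ be a homomorphism into a unital algebra. Suppose given derivations $\partial_{il}$ of $S$, linear maps $\sigma_{il}:S\to S$ and elements $y_{il}\in E$ such that:
\begin{enumerate}
\item $\psi\partial_{il}=(\ad y_{il})\psi$;
\item $\partial_{il'}\sigma_{il}=\delta_{ll'}\,\mathrm{id}$;
\item for $i\neq i'$, $y_{il}$ commutes with $y_{i'l'}$, and $\partial_{il}$ commutes with $\partial_{i'l'}$ and $\sigma_{i'l'}$.
\end{enumerate}
Then $\psi_*:H_n(S;S)\to HH_n(E)$ is zero.
\end{lem}

\begin{proof}
Let $V$ be a vector space with operators $\partial_{il}$ that commute for distinct $i$. Form the cube whose vertex at $I\subseteq\{1,\dots,r\}$ is a sum of copies of $V$ indexed by the tuples $(l_i)_{i\in I}$, and whose edge deleting $i$ applies $\partial_{il_i}$. Let $K(V)$ be its total complex, with this vertex in degree $|I|$.

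We claim that $H_p(K(C_k(S)))=0$ for $p,k\leq n$. Fix $i$ and omit it from the notation. Put $e_l=\sigma_l\partial_l$ and $e_0=\mathrm{id}-\sum_le_l$, so that $\partial_ae_l=0$ whenever $a\neq l$. For each $\mathbf l\in\{0,\dots,r\}^k$, choose $a(\mathbf l)\in\{1,\dots,r\}$ not occurring in $\mathbf l$. Define
\[
\Sigma_a=\sum_{\mathbf l:\,a(\mathbf l)=a}\sigma_a\otimes e_{l_1}\otimes\dots\otimes e_{l_k}.
\]
Then $\sum_a\partial_a\Sigma_a=\sum_{\mathbf l}\mathrm{id}\otimes e_{l_1}\otimes\dots\otimes e_{l_k}=\mathrm{id}$ on $V=C_k(S)$. Moreover, the $\Sigma_a$ commute with the derivations of the other families.

So the edge map $V^r\to V$ of the last family is onto. Hence $K(V)$ is quasi-isomorphic to the shift by one of the complex formed from the kernel of this map and the remaining families. The kernel is invariant under the operators $\partial$ and $\Sigma$ of the remaining families. Repeating this $r$ times proves the claim.

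Consequently the total complex of $K(C_*(S))$ has no homology in degree $n$. Send the copy of $x\in C_k(S)$ indexed by $i_1<\dots<i_p$ and $l_1,\dots,l_p$ to $\pm\iota_{y_{i_1l_1}}\cdots\iota_{y_{i_pl_p}}\psi(x)$. Note that $\ad y$ commutes with $\iota_{y'}$ when $[y,y']=0$. So by (\ref{eq:cartan}), with the usual signs this is a chain map to $C(E)$. It extends $\psi:C(S)\to C(E)$, and the lemma follows.
\end{proof}

\section{Lifting cycles to the unitary group}\label{sec:unitary}

In this section $\A$ is any unital C*-algebra. Let $\mathcal C$ be a category with a functor to the category of free modules $\A^d$. For a bifunctor $F$, contravariant in the first variable, let
\[
C_p(\mathcal C;F)=\bigoplus_{V_0\xrightarrow{f_1}\cdots\xrightarrow{f_p}V_p}F(V_p,V_0).
\]
Its elements are written $m\otimes f_p\otimes\dots\otimes f_1$, and its boundary is given by Hochschild's formula. For $F=\Hom_\A$, the generalized trace is a chain map $\tr:C(\mathcal C;\Hom)\to C(\A)$. Isomorphic functors give the same map on homology. For a subgroup $G$ of $GL_d(\A)$, $H_*(G;\Hom)$ is the group homology $H_*(G;\M_d(\A))$, with the conjugation action.

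Every class in $HH_n(\A)$ is the trace of a class in $H_n(GL_d(\A);\M_d(\A))$ for some $d$. Indeed, the isomorphism from stable K-theory to Hochschild homology factors through the limit of these groups (\cite{Goodwillie}; see also \cite{Loday}, Chapter 13). We will replace $GL_d$ by $U_d$.

\begin{lem}\label{lem:metric}
Let $\I$ be the category of isometries between the modules $\A^d$. Then $\tr:H_n(\I;\Hom)\to HH_n(\A)$ is onto.
\end{lem}

\begin{proof}
Let $\mathcal C$ be the category of split injections between these modules. It contains the groups $GL_d(\A)$, so $H_n(\mathcal C;\Hom)$ maps onto $HH_n(\A)$. For a contravariant functor $Y$ from $\mathcal C$ to sets, let $H(Y)$ be the homology of $\mathcal C$ with coefficients in $F_Y(V,W)=\Q[Y(V)]\otimes\Hom(V,W)$.

Let $P(V)$ be the set of positive invertible operators on $V$, with pullback $h\mapsto f^*hf$. The category of pairs $(V,h)$ and form-preserving maps is equivalent to $\I$, by means of $h^{1/2}$. Hence $H(P)=H_*(\I;\Hom)$, compatibly with traces. It suffices to show that $H(P)\to H(\mathrm{point})$ is bijective.

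Let $Y'=P^k$ and $F'(V,W)=F_{Y'}(V\oplus V,W)$. Let $\eta:V\to V\oplus V$ be one of the inclusions $i_1,i_2$, or their sum. Pullback along $\eta$ gives a map $\eta^*:C(\mathcal C;F')\to C(\mathcal C;F_{Y'})$. A second map doubles all the objects and arrows of a chain and composes the coefficient with $\eta:V_0\to V_0\oplus V_0$. The two maps are homotopic, through the alternating sum over $j$ of the chains
\[
V_0\to\dots\to V_j\xrightarrow{\eta}V_j\oplus V_j\to\dots\to V_p\oplus V_p .
\]
The second map is additive in $\eta$. So $(i_1+i_2)^*=i_1^*+i_2^*$ on homology.

Now let $\alpha,\beta:Y\to P^k$ be natural maps. Compose the last equation with
\[
F_Y\to F',\qquad y\otimes m\mapsto(\alpha(y)\oplus\beta(y))\otimes(m\circ\mathrm{pr}_1).
\]
This gives $(\alpha+\beta)_*=\alpha_*$. By symmetry, $\alpha_*=\beta_*$.

It follows that the simplicial graded vector space $k\mapsto H(P^{k+1})$ is constant. The simplicial set $k\mapsto P(V)^{k+1}$ is contractible for each $V$. The associated spectral sequence therefore gives $H(P)\cong H(\mathrm{point})$.
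\end{proof}

\begin{prop}\label{prop:unitary}
Every class in $HH_n(\A)$ is the trace of a class in $H_n(U_d(\A);\M_d(\A))$, for some $d$.
\end{prop}

\begin{proof}
Let $E=\bigcup_d\A^d$ and $G=\bigcup_dU_d(\A)$. Adjoin $E$ to $\I$, with endomorphisms $G$, with the set $\operatorname{Emb}(V,E)$ of isometries as arrows $V\to E$, and with no arrows from $E$ to $\I$. Call the result $\I'$. Let $\Hom(E,\cdot)$ consist of the matrices with finitely many nonzero entries. Then the trace is defined on $C(\I';\Hom)$.

The quotient of this complex by $C(\I;\Hom)\oplus C(G;\Hom)$ is, up to a shift by one, the total complex $D$ of
\[
D_{pq}=\bigoplus_{V_0\to\dots\to V_p}C_q\big(G;\,\Q[\operatorname{Emb}(V_p,E)]\otimes\Hom(E,V_0)\big),
\]
where $C_q(G;\cdot)$ now denotes group chains. So there is an exact sequence
\[
H_n(D)\to H_n(\I;\Hom)\oplus H_n(G;\Hom)\to H_n(\I';\Hom).
\]
By Lemma \ref{lem:metric}, it suffices to show that $H_n(D)\to H_n(\I;\Hom)$ is onto.

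Up to sign, this map is induced by the $G$-invariant composition map
\[
\Q[\operatorname{Emb}(V,E)]\otimes\Hom(E,W)\to\Hom(V,W),
\]
followed by the augmentation of $C(G;\Q)$. Thus it is enough to prove that $D\to C(\I;\Hom)\otimes C(G;\Q)$ is a quasi-isomorphism, and this can be checked for each fixed $p$.

The group $G$ is transitive on $\operatorname{Emb}(V,E)$, since two isometries with orthogonal ranges are exchanged by a symmetry. The stabilizer $G_V$ of the standard isometry is the stable unitary group of $V^\perp$. Its inclusion in $G$ is the shift endomorphism, which is inner on each $U_d(\A)$. So $H_*(G_V;\Q)\cong H_*(G;\Q)$. Also $H_*(G_V;\Hom(V^\perp,W))=0$, because at each finite stage the central element $-1$ acts as $-1$. Shapiro's lemma finishes the proof.
\end{proof}

\section{The hyperfinite case}

\begin{lem}\label{lem:L2}
Let $N$ be a II$_1$ factor and $X$ a set. Put $\Mul=\ell^\infty(X,N)$ and $L=\ell^\infty(X,L^2(N))$. Then $HH_*(\Mul)\to H_*(\Mul;L)$ is bijective.
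\end{lem}

\begin{proof}
We show that $H_*(\Mul;L/\Mul)=0$. Let
\[
E=\ell^\infty(X,N\otimes B(\ell^2)),\qquad L_E=\ell^\infty(X,L^2(N\otimes B(\ell^2))),\qquad V=L_E/(L_E\cap E).
\]
Then $eEe=\Mul$ and $eVe=L/\Mul$. By Lemma \ref{lem:swindle}, the map $H_*(eEe;eVe)\to H_*(E;V)$ is zero.

This map is also bijective. Indeed, consider the directed set of projections $p\geq e$ in $E$ whose coordinates have bounded trace. By Morita invariance, $H_*(eEe;eVe)\cong H_*(pEp;pVp)$. The union of the $pEp$ is an ideal of $E$. The union of the $pVp$ is $V$, since the class of $\xi$ is represented by $\xi1_{(1,\infty)}(|\xi|)$, whose supports have trace at most $\|\xi\|_2^2$. Now apply (H3).
\end{proof}

\begin{thm}\label{thm:hyperfinite}
Let $N=\R^\omega$, where $\omega$ is a free ultrafilter on a countable set, and let $\Mul=\ell^\infty(X,N)$. Then $HH_n(\Mul)=0$ for $n\geq1$.
\end{thm}

\begin{proof}
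We use induction on $n$, for all $\omega$ and $X$ together. For a homomorphism $\pi:\Gamma\to U(\Mul)$ and a bimodule $V$, write $\tr_\pi:H_*(\Gamma;V)\to H_*(\Mul;V)$ for the natural map. It is unchanged when $\pi$ and the coefficients are conjugated by the same unitary. We regard $\Q$ as the submodule $\Q1$ of $\Mul$.

For $k\geq1$ put $L=2^{k+1}-1$ and $\R_k=(\R^{\otimes L}\rtimes S_L)\otimes\M_L\cong\R$. Let $N'$ be a tracial ultraproduct over $k$ of the factors $\R_k^\omega$, and let $\Mul'=\ell^\infty(X,N')$. For $m\in N$, write $m_j\in\R_k^\omega$ for its copy in the $j$-th tensor factor. All constructions are made coordinatewise over $X$.

The embedding $m\mapsto m_1$ of $\Mul$ in $\Mul'$ is injective on $HH_*$. To see this, note that the vanishing of a class is witnessed by a bounded solution of a finite system of polynomial equations. A solution in $N'$ gives approximate solutions in the $\R_k^\omega$. The embedding $\R\to\R_k$ is a pointwise limit of isomorphisms, so some isomorphism $\R_k^\omega\to N$ fixes the finitely many parameters. We obtain approximate solutions in $N$ with the same norm bound, and a diagonal argument gives an exact one.

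The tensor factors numbered $2,\dots,L$, together with $\M_L$, give a subalgebra $\Mul''$ of $\Mul'$. It commutes with $\Mul$ and is again of the kind considered in the theorem. Let $\pi:\Gamma\to U(\Mul)$, $\rho:\Gamma\to U(\Mul'')$ and $z\in H_n(\Gamma;\Mul)$. Write the image of $z$ under the diagonal as $\sum z'\otimes z''\in H_*(\Gamma;\Mul)\otimes H_*(\Gamma;\Q)$. Naturality of the K\"unneth isomorphism gives
\begin{equation}\label{eq:product}
\tr_{\pi\rho}(z)=\sum\tr_\pi(z')\times\tr_\rho(z'')\quad\text{in }HH_n(\Mul').
\end{equation}

\emph{Step 1: $\tr_\pi(z)=0$ for $z\in H_n(\Gamma;\Q)$.} At level $k$, take
\[
\rho(g)=\sum_{j=1}^L\pi(g)_2\pi(g)_3\cdots\pi(g)_j\otimes e_{jj},
\]
the product being empty for $j=1$. Cyclically shifting both the tensor factors and the basis of $\C^L$ carries $\pi\rho$ to $\rho$, except on a corner of trace $1/L$. So $\pi\rho$ and $\rho$ are conjugate in $\Mul'$. By (\ref{eq:product}) and the induction hypothesis, $\tr_\rho(z)=\tr_\pi(z)+\tr_\rho(z)$. Hence $\tr_\pi(z)=0$.

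\emph{Step 2: general coefficients.} Since $\M_d(\Mul)\cong\Mul$, Proposition \ref{prop:unitary} reduces the theorem to showing that $\tr_\pi(z)=0$ for $z\in H_n(\Gamma;\Mul)$. Write $\Mul=\ell^\infty(X)\oplus\Mul^\circ$, where $\Mul^\circ$ consists of the families of trace zero. Step 1 handles the first summand, because $\tr_\pi$ is linear over the centre. So let $z\in H_n(\Gamma;\Mul^\circ)$.

This time take $\rho(g)=\pi(g)_2\cdots\pi(g)_L$. By (\ref{eq:product}), the induction hypothesis and Step 1 for $\Mul''$, we have $\tr_{\pi\rho}(z)=\tr_\pi(z)$. With $c_j$ as in (\ref{eq:tree}), put
\[
c(m)=\sum_{j<2^k}c_jm_j\qquad(m\in\Mul^\circ).
\]
The $m_j$ are independent and centred, so $\|c(m)\|_4^4\leq3(\sum c_j^2)^2\|m\|^4$, uniformly in $k$. Hence $c$ defines a linear map $\Mul^\circ\to L'=\ell^\infty(X,L^2(N'))$. It is equivariant for $\pi$ and $\pi\rho$.

For $i=0,1$, choose $u_i\in S_L$ with $u_i(j)=2j+i$ for $j<2^k$. These unitaries commute with $\pi\rho$, and
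\[
\sum_{i=0,1}\big(c(m)-u_ic(m)u_i^*\big)=m_1-2^{-k}\sum_{j=2^k}^Lm_j .
\]
The last term has $2$-norm $2^{-k/2}\|m\|_2$, so it vanishes in $L'$. By conjugation invariance, $\tr_{\pi\rho}(z)$ is zero in $H_n(\Mul';L')$. By Lemma \ref{lem:L2} it is zero in $HH_n(\Mul')$. Therefore $\tr_\pi(z)=0$.
\end{proof}

\section{Reducing the norm}\label{sec:norm}

For a unital C*-algebra $\B$, let $J_\B$ be the ideal of $\B_\infty$ given by the sequences $(b_j)$ with $\sup_\tau\tau(b_j^*b_j)\to0$. The supremum is over the tracial states of $\B$.

\begin{lem}\label{lem:kernel}
If $\B$ is unital, nuclear and $\Z$-stable, then $HH_*(J_\B)=0$.
\end{lem}

\begin{proof}
Let $\D\subseteq J_\B$ be a separable C*-subalgebra. Lift a strictly positive contraction in $\D$ to positive contractions $h_j$. Choose $t_j\to0$ with $\sup_\tau\tau(h_j)/t_j\to0$, so that $\sup_\tau d_\tau((h_j-t_j)_+)\to0$.

The Cuntz semigroup of $\B$ is almost unperforated \cite{Rordam}, and its quasitraces are traces \cite{HaagerupQT}. Hence $(h_j-2t_j)_+\otimes1_{N_j}\precsim1$ for some $N_j\to\infty$. Let $g_j=f_j(h_j)$, where $f_j$ is $0$ on $[0,3t_j]$, is $1$ on $[4t_j,\infty)$ and is linear in between. There are then $v_{j1},\dots,v_{jN_j}\in\B$ with $v_{ji}^*v_{ji'}=\delta_{ii'}g_j$.

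These give $v_1,v_2,\dots\in\B_\infty$ with $v_i^*v_{i'}=\delta_{ii'}g$, where $g$ acts as a unit on $\D$. Using the columns $(1,0)^t,(0,v_1)^t,(0,v_2)^t,\dots$, we see that the corner embedding $\D\to\M_2(J_\B)$ factors through the corner embedding $\D\to\D\otimes\K$. The latter is zero on $HH_*$, by (H3) and Lemma \ref{lem:swindle} with $W=\D$ and $V=\D\otimes\K$. Every class comes from some $\D$, so (H2) gives the result.
\end{proof}

\begin{prop}\label{prop:norm}
Let $\A$ be separable, nuclear and $\Z$-stable, and let $n\geq1$. Then $HH_n(\A)\to HH_n(\A_\infty)$ is zero.
\end{prop}

\begin{proof}
Let $\B=\widetilde\A\otimes\Z$, where $\widetilde\A$ is $\A$ with a new unit adjoined. The extension $\A\to\B\to\Z$ splits, so $HH_n(\A_\infty)$ injects into $HH_n(\B_\infty)$. It therefore suffices to treat $x\in HH_n(\B)$.

Let $X$ be the set of unital $*$-homomorphisms $\B\to\R$. By Theorem \ref{thm:hyperfinite}, $x$ dies in $\ell^\infty(X,\R^\omega)$. Since $HH_n$ commutes with filtered colimits, there are a finite tuple $a$ in $\B$, finitely many noncommutative polynomials $h_i$, and a constant $C$, with the following properties.
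\begin{enumerate}
\item If $\chi$ is a unital homomorphism from $\B$ to an algebra in which the system $h_i(\chi(a),z)=0$ has a solution $z$, then $\chi_*(x)=0$.
\item For each $\chi\in X$, this system has a solution in $\R^\omega$ with entries of norm at most $C$.
\end{enumerate}

Fix $\epsilon>0$. For a tuple $z$ in the $C$-ball of $\B$, define an affine function on the tracial states by $F_z(\tau)=\sum_i\tau(|h_i(a,z)|^2)$. For each $\tau$ there is $z$ with $F_z(\tau)<\epsilon$. Indeed, $\pi_\tau(\B)''$ is injective of type II$_1$ with separable predual, so it has the form $L^\infty(Y,\R)$ by \cite{Connes}. Disintegrate $\pi_\tau$ into elements of $X$. By (2), we can measurably choose approximate solutions from a countable dense subset of the $C$-ball of $\R$. Then apply Kaplansky's density theorem.

By the Hahn--Banach theorem, some average $N^{-1}\sum_{j=1}^NF_{z^j}$ is less than $\epsilon$ everywhere. Choose pairwise orthogonal positive contractions $e_1,\dots,e_N\in\Z$ whose traces are very close to $1/N$. They are close to projections in $2$-norm. The tuple $z=\sum_jz^j\otimes e_j$ lies in the $C$-ball of $\B\otimes\Z$, and all traces on $\B\otimes\Z$ are product traces. So $\sum_i\tau(|h_i(a\otimes1,z)|^2)<\epsilon$ for every tracial state $\tau$ of $\B\otimes\Z$.

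Letting $\epsilon\to0$, we solve the system in $(\B\otimes\Z)_\infty/J_{\B\otimes\Z}$. By (1), excision and Lemma \ref{lem:kernel}, $x$ dies in $(\B\otimes\Z)_\infty$. Finally, there are isomorphisms $\phi_j:\B\otimes\Z\to\B$ with $\phi_j(b\otimes1)\to b$ for all $b$ \cite{TW}. They show that $x$ dies in $\B_\infty$.
\end{proof}

\section{Reducing the support}\label{sec:support}

Fix $r\geq1$. Words are in the letters $1,\dots,r$. For a family $(x_w)$ indexed by words, let $x_{l\backslash w}$ mean $x_{w'}$ if $w=lw'$, and $0$ otherwise. For operators $\partial_1,\dots,\partial_r$ and $w=l_1\cdots l_k$, put $\partial_w=\partial_{l_1}\cdots\partial_{l_k}$. In this section $\tau$ is the trace of $\Z\cong\Z^{\otimes\infty}$.

\begin{lem}\label{lem:weyl}
Let $d\geq1$ and $\epsilon>0$. There exist $y_1,\dots,y_r$, $(x_w)_{|w|\leq d}$ and $q\geq0$ in $\Z$ such that, with $\lf=\overline{\Z q}$:
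\begin{enumerate}
\item $x_\emptyset=1$, $\|y_l\|<\epsilon$ and $d_\tau(q)<\epsilon$;
\item all sufficiently long products of the $y_l$ vanish;
\item $\lf y_l\subseteq\lf$ and $[y_l,x_w]-x_{l\backslash w}\in\lf$.
\end{enumerate}
\end{lem}

\begin{proof}
Take commuting variables $t_w$ of degree $|w|$ for $1\leq|w|\leq d$, and put $t_\emptyset=1$. Let $V_D$ be the space of polynomials of degree at most $D$, with the monomials as an orthonormal basis. On $V_D$, let $Y_l$ be the derivation $t_w\mapsto t_{l\backslash w}$, which lowers the degree. Let $X_w$ be multiplication by $t_w$ followed by truncation.

Then $[Y_l,X_w]=X_{l\backslash w}$ on $V_{D-d}$. The projection $Q$ onto $V_{D-d}^\perp$ satisfies $QY_l=QY_lQ$. Put $N=\dim V_D$. This is asymptotic to a constant times a power of $D$, so $\operatorname{rank}(Q)/N\to0$ as $D\to\infty$.

By \cite{RW} there is a completely positive contractive order zero map $\phi:\M_N\to\Z$ with $d_\tau(1-h)\leq1/N$, where $h=\phi(1)$. Recall that $h$ commutes with the range of $\phi$, and that $\phi(a)\phi(b)=h\phi(ab)$. Put $q=1-h+\phi(Q)$. Then $d_\tau(q)<\epsilon$ for large $D$. The left ideal $\lf$ contains $1-h$ and $\phi(Q)$, and hence every $\phi(aQ)=(1-h)\phi(aQ)+\phi(a)\phi(Q)$.

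Now take $y_l=s\phi(Y_l)$ and, for $w\neq\emptyset$, $x_w=s^{-|w|}\phi(X_w)$, where $s>0$ is small.
\end{proof}

\begin{lem}\label{lem:tower}
Write $\Z^{\otimes\infty}=\Z_1\otimes\Z_2\otimes\cdots$. There exist integers $0=d_0<d_1<\cdots$, contractions $y_l=\sum_Ky_l^K$ with $y_l^K\in\Z_K$, positive contractions $q_K\in\Z_K$ with $d_\tau(q_K)<2^{-K}$, and elements $f_{w,K}\in\Z_1\otimes\dots\otimes\Z_K$ for $|w|\leq d_K$, with the following properties. Put $\partial_l=\ad y_l$ and $\lf_K=\overline{\Z^{\otimes\infty}q_K}$.
\begin{enumerate}
\item[(a)] $\lf_Ky_l\subseteq\lf_K$.
\item[(b)] For $|w|\geq d_K$, $\partial_w$ vanishes on $\B\otimes\Z_1\otimes\dots\otimes\Z_{K-1}$, for any C*-algebra $\B$.
\item[(c)] $f_{\emptyset,K}=1$ and $\partial_lf_{w,K}-f_{l\backslash w,K}\in\lf_K$.
\item[(d)] $f_{w,K}-f_{w,K-1}\in\lf_{K-1}$ for $K\geq2$ and $|w|\leq d_{K-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
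Start with $f_{\emptyset,0}=1$, and suppose that the stages before $K$ are complete. All sufficiently long products of the elements $\sum_{k<K}y_l^k$ vanish, so we can choose $d_K$ satisfying (b). Apply Lemma \ref{lem:weyl} in $\Z_K$, with $d=2d_K$ and $\epsilon=2^{-K}$. This gives $y_l^K$, $x_w$ and, after scaling, $q_K$. Property (a) is immediate.

Let $W$ be the vector space with basis the words of length at most $d_K$, and let $\partial_lw=l\backslash w$. Define a linear map $g:W\to\Z_1\otimes\dots\otimes\Z_{K-1}$ by $g(w)=f_{w,K-1}$ for $|w|\leq d_{K-1}$, and $g(w)=0$ for longer words. Let the $\partial_l$ act on linear maps by commutators. Then $\partial_vg=0$ for $|v|\geq2d_K$. Put
\[
g'=\sum_{|v|<2d_K}(-1)^{|v|}x_v\,\partial_vg,\qquad f_{w,K}=g'(w).
\]
Modulo $\lf_K$, the terms of $\partial_lg'$ cancel in pairs: differentiating $x_{lv}$ cancels differentiating $\partial_vg$. Also $(\partial_vg)(\emptyset)=0$ for $v\neq\emptyset$. This gives (c).

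The span of the words of length at most $d_{K-1}$ is invariant. On it, each $\partial_lg$ takes values in $\lf_{K-1}$. By (a), so does each $\partial_vg$ with $v\neq\emptyset$. This gives (d).
\end{proof}

\begin{df}\label{df:growth}
Let $(\Lambda_K)$ be an increasing sequence with $\Lambda_K\geq2^K$. A sequence of nonnegative numbers is \emph{moderate} if it is $O(\Lambda_{K+p}^p)$ for some $p$. It is \emph{negligible} if its product with each moderate sequence is bounded. For sequences of operators, these terms refer to the norms.
\end{df}

Both classes are invariant under shifts of the index. Positive powers and tail sums of negligible sequences are negligible, and $(\Lambda_{2K}^{-K})$ is negligible.

For a multiplier $a$ of a C*-algebra $\A$, let $H_a$ be the Hilbert module $\overline{a\A}$. We write $H\hookrightarrow H'$ if $H$ is isomorphic to a closed submodule of $H'$. An adjointable operator and its adjoint have isomorphic range closures \cite{Lance}. Hence
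\begin{equation}\label{eq:modules}
H_a\cong H_{a^*}\qquad\text{and}\qquad\overline{a_1\A+a_2\A}\hookrightarrow H_{a_1^*}\oplus H_{a_2^*}.
\end{equation}
It follows that
\[
\J=\Big\{(a_k)\in\prod_{k\geq1}\A:\text{ there is }C\text{ with }H_{a_k}^{\oplus k}\hookrightarrow\A^{\oplus C}\text{ for all }k\Big\}
\]
is a $*$-ideal of $\prod\A$, invariant under multipliers.

\begin{prop}\label{prop:support}
Let $\A$ be $\Z$-stable and $x\in HH_n(\A)$. Then the image of $x$ under the diagonal map $\A\to\prod\A$ comes from $HH_n(\J)$.
\end{prop}

\begin{proof}
We construct an algebra to which Lemma \ref{lem:derivations} applies.

\emph{Step 1: placing the constants.} Take the data of Lemma \ref{lem:tower} with $r=n+1$. Choose $(\Lambda_K)$ as in Definition \ref{df:growth}, with $\Lambda_K\geq\sum_{|w|\leq d_K}2^{|w|}\|f_{w,K}\|$.

Write $\A=\A_0\otimes\Z^{\otimes\infty}$. Let $\A_K$ be the tensor product of $\A_0$ with the first $n_K$ copies of $\Z$, where $n_0=0$. We choose $n_K\geq n_{K-1}+r$ so large that $\dist(a,\A_K)$ is negligible for each entry $a$ of a cycle representing $x$.

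For $1\leq i\leq r$, make a copy of the data of Lemma \ref{lem:tower} by putting $\Z_K$ in the tensor factor numbered $n_{K-1}+i$. This gives multipliers $y_{il}$, $q_{i,K}$ and $f_{i,w,K}$ of $\A$, which commute for distinct $i$. Put
\[
\partial_{il}=\ad y_{il},\qquad s_k=\sum_i\sum_{K\geq k}2^{-K}q_{i,K},\qquad L_k=\overline{\A s_k}.
\]
The $L_k$ are decreasing closed left ideals, invariant under the $\partial_{il}$. Since $\A_{k-1}$ commutes with $s_k$,
\begin{equation}\label{eq:ideal}
L_k\A_{k-1}\subseteq L_k .
\end{equation}
We have $k\,d_\tau(s_k)\leq r$. So $H_{s_k}^{\oplus k}\hookrightarrow\A^{\oplus(r+1)}$, by strict comparison and stable rank one in $\Z$ and \cite{CEI}. In particular $\prod_kL_k\subseteq\J$.

\emph{Step 2: the algebra $S$.} Consider moderate sequences $a=(a_K)$ with $a_K\in\A_K$, and put $a_{-1}=0$. Let $\N$ consist of those for which $\dist(a_K,L_{K-p})$ is negligible for some $p$. Let $\mathcal S$ consist of those with $(a_K-a_{K-1})\in\N$. Then $\N\subseteq\mathcal S$, and $\N$ is invariant under left multiplication by $\mathcal S$.

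It is also invariant under right multiplication by $b\in\mathcal S$. Indeed,
\[
a_Kb_K=a_Kb_{K-p-1}+a_K(b_K-b_{K-p-1}).
\]
The first term is in $\N$ by (\ref{eq:ideal}), and the second is a left multiple of an element of $\N$. It follows that $\mathcal S$ is an algebra and $\N$ is an ideal. Put $S=\mathcal S/\N$. The derivations $\partial_{il}$ act on $S$.

The elements $a\in\A$ with $\dist(a,\A_K)$ negligible form a subalgebra. Choosing approximants with negligible errors defines a homomorphism from this subalgebra to $S$. So our cycle gives a cycle in $C_n(S)$.

\emph{Step 3: integration.} Fix $i$ and omit it from the notation. For $a\in\mathcal S$, define
\begin{equation}\label{eq:sigma}
(\sigma_la)_K=\sum_{|w|<d_K}(-1)^{|w|}f_{wl,K}\,\partial_w(a_{K-1}).
\end{equation}
The operator applied to $a_{K-1}$ has norm at most $\Lambda_K$ and preserves each $L_k$. So $\sigma_l$ preserves $\N$. By Lemma \ref{lem:tower}(b), the difference $(\sigma_la)_K-(\sigma_la)_{K-1}$ equals
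\begin{multline*}
\sum_{|w|<d_K}(-1)^{|w|}f_{wl,K}\,\partial_w(a_{K-1}-a_{K-2})\\
+\sum_{|w|<d_{K-1}}(-1)^{|w|}(f_{wl,K}-f_{wl,K-1})\,\partial_w(a_{K-2}).
\end{multline*}
The first sum defines an element of $\N$. The second lies in $L_{K-1}$, by (d) and because $\A_{K-2}$ commutes with $q_{K-1}$. Hence $\sigma_l$ preserves $\mathcal S$ and acts on $S$.

Apply $\partial_{l'}$ to (\ref{eq:sigma}). By (b) and (c), the terms cancel in pairs modulo $L_K$, except for the one that differentiates $f_{l,K}$. So
\[
\partial_{l'}(\sigma_la)_K-\delta_{ll'}a_{K-1}\in L_K .
\]
Therefore $\partial_{l'}\sigma_l=\delta_{ll'}\,\mathrm{id}$ on $S$. Clearly $\sigma_{il}$ commutes with $\partial_{i'l'}$ for $i'\neq i$.

\emph{Step 4: the homomorphism.} Let $a\in\mathcal S$ and fix $k$. The sequence $(a_K)$ converges in the Banach space $\A/L_k$, with negligible error. Let $a^{[k]}\in\A$ represent its limit. Then $\psi(a)=(a^{[k]})_k$ is a well-defined linear map $S\to\prod\A/\J$, and it intertwines $\partial_{il}$ and $\ad y_{il}$.

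For $a,b\in\mathcal S$ we have
\[
a_Kb_K-a^{[k]}b^{[k]}=a_K(b_K-b^{[k]})+(a_K-a^{[k]})b^{[k]}.
\]
Since $(a_K)$ is moderate, letting $K\to\infty$ shows that
\[
(ab)^{[k]}-a^{[k]}b^{[k]}\in\overline{L_k+L_kb^{[k]}}.
\]
By (\ref{eq:modules}), the Hilbert module of this element embeds in $H_{s_k}^{\oplus2}$. So $\psi$ is multiplicative.

Now apply Lemma \ref{lem:derivations}, taking for $E$ the split extension of $\Z^{\otimes\infty}$ by $\prod\A/\J$. The image of $x$ vanishes in $HH_n(E)$. By excision it vanishes in $HH_n(\prod\A/\J)$, and a second application of excision completes the proof.
\end{proof}

\section{The main theorem}\label{sec:main}

Fix $n\geq1$. Let $\mathfrak D$ be the class of separable nuclear $\Z$-stable C*-algebras. It is closed under countable $c_0$-sums and hereditary subalgebras \cite{TW}.

Finitely presented algebras will be nonunital and will come with a finite generating set. For a homomorphism $\rho$ from such an algebra to a C*-algebra, let $\|\rho\|$ be the largest norm of the image of a generator.

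\begin{df}
A \emph{formula} is a pair $(P,\xi)$, with $P$ finitely presented and $\xi\in HH_n(P)$. A \emph{step} from $(P,\xi)$ consists of a formula $(P',\xi')$, a finitely presented algebra $Q$, and homomorphisms $\alpha:P\to Q$ and $\beta:P'\to Q$ with $\alpha_*\xi=\beta_*\xi'$. An \emph{extension} of $\rho:P\to B$ is a homomorphism $\theta:Q\to B$ with $\theta\alpha=\rho$.
\end{df}

There are only countably many steps. Suppose that $\rho_*\xi\in HH_n(B)$ comes from a subalgebra $I$ of $B$. Since $HH_n$ commutes with filtered colimits, there are then a step and an extension $\theta$ with $\theta\beta(P')\subseteq I$.

\begin{lem}\label{lem:step}
For each formula $(P,\xi)$ there are a step and an integer $C$ with the following property. For all $\epsilon>0$ and $N\geq1$, there is $\delta>0$ such that whenever $\D\in\mathfrak D$, $\rho:P\to\D$, $\|\rho\|<\delta$ and $\delta'>0$, there is an extension $\theta$ with $\|\theta\|<\epsilon$ and
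\begin{enumerate}
\item $\|\theta\beta\|<\delta'$;
\item $\theta\beta(P')$ lies in a hereditary subalgebra $\D'$ with $(\overline{\D'\D})^{\oplus N}\hookrightarrow\D^{\oplus C}$.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to prove the lemma once with (1) alone and once with (2) alone. Indeed, follow a step of the first kind by a step of the second kind, taking the pushout of the two algebras $Q$. The first step makes its output as small as we please. So the extension in the second step can be made small enough that (1) persists, while $\delta$ remains independent of $\delta'$.

Suppose that one of the two statements fails. Enumerate the pairs consisting of a step and an integer $C$ by $s=1,2,\dots$. For each $s$ there are $\epsilon_s$, $N_s$ and counterexamples $(\D_{si},\rho_{si},\delta'_{si})$ with $\|\rho_{si}\|<1/(s+i)$. Together they give $\rho:P\to\D=\bigoplus_{s,i}\D_{si}$. Let $x=\rho_*\xi$.

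For (2), apply Proposition \ref{prop:support} to $x$. We get a step and an extension $Q\to\prod\D$ carrying $P'$ into $\J$. Let $(a_k)\in\J$ be the sum of $g^*g+gg^*$ over the images $g$ of the generators of $P'$, and take $C$ for $(a_k)$ from the definition of $\J$. Let $s$ be the number of this pair. The coordinate $k=N_s$ is an extension $Q\to\D$ satisfying (2). Its component in $\D_{si}$ has norm less than $\epsilon_s$ for large $i$. This is a contradiction.

For (1), let $I=\bigoplus_{s,i}\ell^\infty(\D_{si})$ and $I_0=\bigoplus_{s,i}c_0(\D_{si})$. Represent $x$ by a cycle in $C_n(\D)$. Its coefficients lie in $\nu\D$ for some strictly positive scalar family $\nu=(\nu_{si})$ tending to zero. Multiplication by $\nu$ is an injective bimodule map. So the cycle is obtained from another cycle $x'$ by multiplying the coefficients by $\nu$.

By Proposition \ref{prop:norm}, $x'$ bounds a chain over $\prod_{s,i}(\D_{si})_\infty$ whose entries are bounded families. Multiplying the coefficients of this chain by $\nu$ puts them in the ideal $I/I_0$ of the bounded product. By (H2), $x$ vanishes in $HH_n(I/I_0)$. So its image in $HH_n(I)$ comes from $I_0$.

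We obtain a step and an extension $Q\to I$ carrying $P'$ into $I_0$. Let $s$ number this step, with any $C$. For large $i$, the component in $\ell^\infty(\D_{si})$ has norm less than $\epsilon_s$. A sufficiently late coordinate of that component satisfies (1) for $\delta'_{si}$. This is again a contradiction.
\end{proof}

\begin{thm}\label{thm:main}
Let $\A$ be a nuclear $\Z$-stable C*-algebra. Then $HH_0(\A)=E_u$, and $HH_n(\A)=0$ for all $n\geq1$.
\end{thm}

\begin{proof}
Degree zero is the theorem of Ng and Robert \cite{NgRobert}. Let $n\geq1$ and $x\in HH_n(\A)$. Since $\A$ is a directed union of members of $\mathfrak D$, we may assume that $\A\in\mathfrak D$. We choose all the formulas first, and only then their values in $\A$.

\emph{Step 1: the formulas.} By Proposition \ref{prop:norm}, the constant class $x\in HH_n(\ell^\infty(\A))$ comes from $c_0(\A)$. So there is a formula $(P_0,\xi_0)$ admitting homomorphisms to $\A$ of arbitrarily small norm that send $\xi_0$ to $x$. Applying Lemma \ref{lem:step} repeatedly gives formulas $(P_k,\xi_k)$, steps
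\[
P_k\xrightarrow{\alpha_k}Q_k\xleftarrow{\beta_k}P_{k+1},
\]
and integers $C_k$.

By Lemma \ref{lem:product}, there is a class $\Xi\in HH_n(\prod_k\M_{e_k}(P_k^+))$ with components $\xi_k$. By the same lemma, there are $d_k\geq e_k,e_{k+1}$ such that the two homomorphisms
\[
(a_k)\mapsto(\alpha_k(a_k))\qquad\text{and}\qquad(a_k)\mapsto(\beta_k(a_{k+1}))
\]
into $\prod_k\M_{d_k}(Q_k^+)$ agree on $\Xi$. The class $\Xi$ comes from a finitely generated subalgebra $\mathcal P$. The equality holds in a finitely generated subalgebra $\mathcal Q$ containing both images of $\mathcal P$.

Choose $(\Lambda_k)$ so that the scalar parts of the generators of $\mathcal Q$ are moderate. Then choose $\epsilon_k>0$ so small that, under any homomorphisms $\theta_k$ from $Q_k$ to C*-algebras with $\|\theta_k\|<\epsilon_k$, the nonscalar parts of these generators become negligible. The same then holds for all elements of $\mathcal Q$.

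\emph{Step 2: their values.} Let $\delta_k$ be given by Lemma \ref{lem:step} for $\epsilon_k$ and $N_k=d_{k+1}+C_{k+1}$. Put $\D_0=\A$, and choose $\rho_0:P_0\to\A$ with $\|\rho_0\|<\delta_0$ and $(\rho_0)_*\xi_0=x$. Inductively, we get extensions $\theta_k:Q_k\to\D_k$ of $\rho_k$ with $\|\theta_k\|<\epsilon_k$, such that $\rho_{k+1}=\theta_k\beta_k$ has norm less than $\delta_{k+1}$ and takes values in a hereditary subalgebra $\D_{k+1}\subseteq\D_k$. Moreover, the modules $H_k=\overline{\D_k\A}$ satisfy
\[
H_{k+1}^{\oplus d_{k+1}}\oplus H_{k+1}^{\oplus C_{k+1}}\hookrightarrow H_k^{\oplus C_k}.
\]
Composing these embeddings, we get $\bigoplus_kH_k^{\oplus d_k}\hookrightarrow\A^{\oplus d}$, where $d=d_0+C_0$. Compact operators on a closed submodule extend to the ambient module. So this gives a $*$-homomorphism
\[
\Sigma:\bigoplus_k\M_{d_k}(\D_k)\to\M_d(\A).
\]

\emph{Step 3: summation.} Let $\N_e$ be the algebra of negligible sequences in $\prod\M_{e_k}(\D_k)$, and let $\mathcal S_e$ be the algebra of moderate sequences in $\prod\M_{e_k}(\C)$. The $\rho_k$ map $\mathcal P$ to the split extension $\mathcal S_e\oplus\N_e$. By excision, its homology is naturally $HH_n(\mathcal S_e)\oplus HH_n(\N_e)$. The second component of the image of $\Xi$ gives a class
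\[
X\in HH_n\Big(\bigoplus_k\M_{e_k}(\D_k)\Big).
\]
Write $X=X_0+X'$, according to the summands $k=0$ and $k\geq1$. Then $X_0$ corresponds to $x$ under Morita invariance.

Let $j_0(a)_k=a_k$ and $j_1(a)_k=a_{k+1}$, viewed as homomorphisms into $\bigoplus_k\M_{d_k}(\D_k)$. The $\theta_k$ map $\mathcal Q$ to the analogous split extension with sizes $d_k$, and Definition \ref{df:growth} is shift invariant. So the equality in Step 1 gives $(j_0)_*X=(j_1)_*X$. That is,
\[
(j_0)_*X_0+(j_0)_*X'=(j_1)_*X'.
\]

On the summands $k\geq1$, the maps $\Sigma j_0$ and $\Sigma j_1$ come from two embeddings of the same Hilbert module $H'=\bigoplus_{k\geq1}H_k^{\oplus e_k}$ in $\A^{\oplus d}$. The direct sum of these embeddings gives a homomorphism $\M_2(\K(H'))\to\M_2(\M_d(\A))$. By (H2), the two maps therefore agree on homology. Hence $(\Sigma j_0)_*X_0=0$.

The same argument identifies $(\Sigma j_0)_*X_0$ with the image of $x$ under the corner embedding $\A\to\M_d(\A)$. So $x=0$.
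\end{proof}

\begin{cor}\label{cor:K}
Let $\A$ be a unital nuclear $\Z$-stable C*-algebra.
\begin{enumerate}
\item $HC_{2j}(\A)\cong E_u$ and $HC_{2j+1}(\A)=0$ for all $j\geq0$.
\item The homology of the discrete $\Q$-Lie algebra $\mathfrak{gl}_\infty(\A)$ is the exterior algebra on one copy of $E_u$ in each odd degree.
\item If $I$ is a nilpotent ideal of a unital $\Q$-algebra $B$, then for $n\geq1$,
\[
K_n(\A\otimes_\Q B,\A\otimes_\Q I)\cong E_u\otimes_\Q HC_{n-1}(B,I).
\]
In particular, $K_n(\A[t]/t^{m+1},(t))$ is $E_u^m$ for odd $n$ and zero for even $n$.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem \ref{thm:main}, the universal trace is a quasi-isomorphism of mixed complexes from $C(\A)$ to $E_u$, placed in degree zero. This gives (1). Part (2) follows by the Loday--Quillen--Tsygan theorem (\cite{Loday}, 10.2). Part (3) follows from Goodwillie's theorem \cite{Goodwillie} and the K\"unneth formula for mixed complexes \cite{Kassel}. For the last assertion, recall that $HC_j(\Q[t]/t^{m+1},(t))$ is $\Q^m$ for even $j$ and zero for odd $j$.
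\end{proof}

\begin{cor}\label{cor:C}
Let $\A$ be a unital nuclear $\Z$-stable C*-algebra, and let $k$ be a subfield of $\C$. Then the $k$-linear Hochschild and cyclic homology of $\A$ vanish in odd degrees, and
\[
HH_{2j}(\A/k)\cong E_u\otimes_k\operatorname{Sym}_k^j\Omega^1_{k/\Q},\qquad
HC_{2j}(\A/k)\cong\bigoplus_{i=0}^jHH_{2i}(\A/k).
\]
\end{cor}

\begin{proof}
The Hochschild complex $C(\A)$ is a degreewise flat module over the simplicial commutative ring $C(k)$, and $C(\A/k)=C(\A)\otimes_{C(k)}k$. By Theorem \ref{thm:main}, this module is equivalent to $E_u$, on which $C(k)$ acts through $k$. Hence
\[
C(\A/k)\simeq E_u\otimes_k\big(k\otimes^{\mathbb L}_{C(k)}k\big).
\]
The homology of $C(k)$ is the exterior algebra over $k$ on $\Omega^1_{k/\Q}$, placed in degree one. The Tor spectral sequence for $k\otimes^{\mathbb L}_{C(k)}k$ therefore has $\operatorname{Sym}^j_k\Omega^1_{k/\Q}$ in total degree $2j$, and nothing in odd degrees. So it collapses. The statement about cyclic homology follows from Connes' exact sequence.
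\end{proof}

\end{document}
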